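# Matroid Selection and Truthful Auctions under Mixed Adversarial and Stochastic Demand

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study online allocation when some customers arrive at uniformly random times, an adversary schedules any number of others, and the seller cannot tell the two groups apart. This is the Byzantine secretary model. For a general matroid of rank $r$ on $n$ elements, the best known competitive ratio in this model is $O((\log^* n)^2\log r)$, and it has been open whether a sublogarithmic ratio is possible. We give an $O(\log\log r)$-competitive algorithm for every matroid. For combinatorial auctions with $m$ items, the same approach gives posted-price mechanisms with ratio $O(\log\log m)$ for XOS valuations and $O((\log\log m)^2)$ for subadditive valuations. These yield universally truthful offline mechanisms that improve, by a factor of $\log\log m$ in each case, the best ratios we know of for polynomially many queries. Both designs use thresholds that relax at a constant rate. The adversary can keep such a threshold at the wrong height for only a small part of the horizon, and a randomly timed customer is likely to miss that part.

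## 1. Introduction

A seller who has no demand forecast must set prices from the customers she has already seen. Random arrival order makes this possible, because early customers then resemble late ones. The assumption is fragile. A few strategically timed customers can push a learned price so high that nothing sells, or lead the seller to release inventory far too cheaply.

Hwang, Jaillet and Manshadi (2018) showed that random arrivals remain useful even when they are hidden among adversarial ones. Their setting has one resource and two fares. Their non-adaptive algorithm never identifies the stochastic customers and uses only the fact that they are spread over the horizon. It compares its sales with an *evolving threshold* that grows linearly in time, and it adds a *fixed threshold* to collect revenue from adversarial demand. For the secretary problem, they also showed that randomizing the observation period helps.

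We study such mixed demand in two problems in which the constraints are combinatorial and the values are arbitrary.

The first is the matroid secretary problem in the Byzantine model of Bradac et al. (2020). They obtained a ratio of $O((\log\log n)^2)$ for partition matroids, but only $O(\log n)$ for general matroids. Argue et al. (2022) improved the latter to $O((\log^* n)^2\log r)$. A factor of $\log r$ is what one loses by guessing a single price, and no algorithm was known to avoid it. **We prove a ratio of $O(\log\log r)$ for every matroid** (Theorem 1). The algorithm queries only elements that have arrived, and its ratio does not depend on the number of adversarial customers.

The second is welfare maximization in combinatorial auctions. How well a truthful mechanism can do with polynomially many queries is a central question of algorithmic mechanism design. Even without adversarial arrivals, the best ratios we know of for universally truthful mechanisms are $O((\log\log m)^2)$ for XOS valuations and $O((\log\log m)^3)$ for subadditive ones (Assadi, Kesselheim and Singla 2021). **We obtain $O(\log\log m)$ and $O((\log\log m)^2)$**, both online in the Byzantine model (Theorem 2) and offline (Corollary 1).

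The two analyses share a method. A preliminary step confines the relevant values to $L$ powers of two, where $L$ is logarithmic in $r$ or $m$. We then fix a stochastic customer and run the process without her. The number of powers of two that separate her value from the competition can halve only $\log L$ times. A threshold that relaxes in $\Theta(\log L)$ equally spaced steps can therefore keep up with this gap for a constant fraction of the horizon. The only randomness used in this argument is her own arrival time and the seller's coins, so everyone else may be adversarial.

Our results are upper bounds. In particular, we do not resolve whether an offline truthful mechanism can achieve a constant ratio with polynomially many queries.

Section 2 reviews related work, and Section 3 presents the model and the preliminary step. Sections 4 and 5 treat matroids and auctions. Section 6 derives the offline mechanism and compares guarantees, and Section 7 concludes. One calculation is deferred to the appendix.

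## 2. Literature Review

We group earlier work by its assumptions on demand and indicate which ideas we borrow.

**Random-order models:** Babaioff, Immorlica and Kleinberg (2007) introduced the matroid secretary problem and obtained a ratio of $O(\log r)$ from one random threshold. Lachish (2014) and Feldman, Svensson and Zenklusen (2015) improved it to $O(\log\log r)$. A constant ratio was reached in 2026; see Abdi et al. (2026) for the optimal ratio $e$. These improvements require the observed elements to be a random sample of all elements, which fails in our setting. Our fixed threshold rule is that of Babaioff et al., and our frozen threshold rule uses a chain of minors in the manner of Feldman et al. The new component is the evolving threshold rule.

**Mixed models:** In Hwang et al. (2018), a random subset of an adversarial sequence is reshuffled. Kesselheim and Molinaro (2020) allow bursts of adversarial arrivals. In the Byzantine model, the adversary also decides who belongs to each group. For this model, Argue et al. (2022) obtain a constant ratio for packing problems with large capacities, and Ghuge, Singla and Wang (2025) obtain a ratio close to one. These packing results do not cover unit capacities or general matroids. From Bradac et al. (2020) we take the principle that a time interval either earns value or narrows the range of plausible thresholds. Their cascading budgets also lower thresholds as time passes.

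**Truthful combinatorial auctions:** For XOS valuations, the successive ratios are $O(\log^2 m)$ (Dobzinski, Nisan and Schapira 2006), $O(\log m\log\log m)$ (Dobzinski 2007), $O(\log m)$ (Krysta and Vöcking 2012), $O(\sqrt{\log m})$ (Dobzinski 2016), $O((\log\log m)^3)$ (Assadi and Singla 2019), and $O((\log\log m)^2)$ (Assadi et al. 2021). The last two papers search for prices using random batches of bidders.

We take from Krysta and Vöcking the idea of selling virtual copies of an item at increasing prices, which builds on Bartal, Gonen and Nisan (2003). Doubling prices requires $O(\log m)$ copies. We need only $O(\log\log m)$, because our price exponent moves by a doubling search (Bentley and Yao 1976) whose step is controlled by an evolving threshold. Estimating the scale from a sample, and auctioning the grand bundle to handle a dominant bidder, are standard since Dobzinski et al. (2006).

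## 3. Model and Preliminaries

An adversary chooses finitely many customers, their valuations, and a partition of them into an *adversarial group* $\mathcal A$ and a *stochastic group* $\mathcal S$. It also chooses distinct arrival times in $[0,1]$ for the members of $\mathcal A$. Each member of $\mathcal S$ then receives an independent uniform arrival time in $[0,1]$. The seller sees arrival times and can query the customers who have arrived. She does not see their groups, and her decisions are immediate and irrevocable.

We consider two allocation problems.

- **Matroid selection.** Customers are the elements of a loopless matroid, and customer $e$ has value $w(e)\ge0$. The accepted set must be independent. The seller knows an upper bound $r$ on the rank and can test the independence of sets of customers who have arrived.
- **Combinatorial auctions.** There is a known set $M$ of $m$ items. Customer $e$ has a monotone valuation $v_e$ with $v_e(\emptyset)=0$. We assume it is *subadditive*: $v_e(X\cup Y)\le v_e(X)+v_e(Y)$. It is *XOS* if it is a maximum of nonnegative additive functions, a class that includes all monotone submodular valuations. A *value query* returns $v_e(X)$, and a *demand query* returns a utility-maximizing bundle at given item prices. We put $w(e)=v_e(M)$.

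In both problems, $w(e)$ is the customer's *stand-alone value*. The objective $ALG$ is the total value of the allocation, and $OPT(X)$ is the offline optimum over a set $X$ of customers. Let $e_1$ and $e_2$ be the stochastic customers with the largest and second-largest stand-alone values, with ties broken arbitrarily.

**Definition 1.** Let $V^*=OPT(\mathcal S\setminus\{e_1\})$. An algorithm is *$\alpha$-competitive* if $\mathbb E[ALG]\ge V^*/\alpha$ on every instance.

This is the benchmark of Bradac et al. (2020), who show that $e_1$ must be excluded even when there is a single item.

All our algorithms post prices. The offer made to a customer depends only on the seller's coins, the time, and earlier arrivals. Truthful reporting of valuations is therefore a dominant strategy for every outcome of the coins. Such a mechanism is called *universally truthful*.

### 3.1. Notational Conventions

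Logarithms are base two unless marked otherwise. Let $R=r$ for matroids and $R=m$ for auctions, and define
$$h=\lceil\log(17+5\log R)\rceil,\qquad L=2^h.$$
We write $O(\log\log R)$ for $O(h)$.

We assume $V^*>0$, since otherwise there is nothing to prove. Put $\theta=w(e_2)$. At most $R$ customers contribute to any solution, so
$$\theta\le V^*\le R\theta.$$
An instance is *calibrated* if every stand-alone value is less than $2^L$.

### 3.2. Estimating the Scale of Demand

The largest value seen in a window may exceed $\theta$ by an arbitrary factor. We show that whenever this is a danger, a rule with a random observation period already earns enough.

> **Algorithm 1 (Single-winner rule).**
> 1. Draw an integer $j\ge2$ with probability $2^{1-j}$. Independently, draw $k\in\mathbb Z$ with probability proportional to $(1+|k|)^{-2}$.
> 2. Sell nothing before time $2^{1-j}$. Let $U$ be the largest stand-alone value seen in $[2^{-j},2^{1-j})$, or $0$ if there is none.
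> 3. Serve the first later customer whose stand-alone value is at least $2^kU$, at that price. In an auction she receives all of $M$.

**Lemma 1.** *At least one of the following holds:*

*(a) Algorithm 1 earns at least $2^{-15}V^*$ in expectation.*

*(b) $V^*>2\theta$, and every adversarial customer arriving in $[1/4,1]$ has stand-alone value at most $64R^2\theta$.*

The proof is in the appendix. Under (b), one window suffices to calibrate the instance.

> **Algorithm 2 (Calibration for a procedure $P$).**
> 1. Sell nothing before time $1/2$. Let $U$ be the largest stand-alone value seen in $[1/4,1/2)$. Stop if there is no positive value.
> 2. Run $P$ on the arrivals in $[1/2,1]$, with time rescaled to $[0,1]$ and values measured in units of $\beta=U/(2^{10}R^3)$.

**Lemma 2.** *Suppose that $P$ is feasible on every input and that, on every calibrated instance,*
$$\mathbb E[P]\ge\frac{OPT(\mathcal S)-4R}{\alpha}.\tag{1}$$
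*Under (b), Algorithm 2 earns at least $V^*/(128\alpha)$ in expectation. Hence choosing between Algorithms 1 and 2 with a fair coin is $\max\{2^{16},256\alpha\}$-competitive.*

*Proof.* Condition on $e_1$ arriving in $[0,1/4)$ and $e_2$ arriving in $[1/4,1/2)$. This event has probability $1/16$. On it, $U$ is a constant in $[\theta,64R^2\theta]$, and the other stochastic arrival times are still independent and uniform.

Every arrival in $[1/2,1]$ then has stand-alone value at most
$$64R^2\theta\le64R^2U=2^{16}R^5\beta<2^L\beta.$$
Let $\mathcal S'$ be the set of stochastic customers arriving in $[1/2,1]$. Given $\mathcal S'$, procedure $P$ faces a calibrated instance with stochastic group $\mathcal S'$.

Each member of $\mathcal S\setminus\{e_1,e_2\}$ lies in $\mathcal S'$ with probability $1/2$, so
$$\mathbb E[OPT(\mathcal S')]\ge(V^*-\theta)/2\ge V^*/4.$$
In the original units, the additive term in (1) is $4R\beta\le\theta/4\le V^*/8$. The conditional expected value is therefore at least $V^*/(8\alpha)$. The last claim follows from Lemma 1. ∎

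It remains to design procedures that satisfy (1).

## 4. An Algorithm for General Matroids

### 4.1. The Algorithm

The *class* of a customer is $c(e)=\min\{L,\lfloor\log w(e)\rfloor+1\}$ if $w(e)\ge1$, and $c(e)=0$ otherwise. For an integer $x\ge1$, let $F_x(t)$ be the set of customers of class at least $x$ who arrive strictly before time $t$. Define the *level* of $e$ by
$$\ell_e(t)=\max\bigl(\{0\}\cup\{x\ge1:e\in\operatorname{span}F_x(t)\}\bigr).$$
The level is nondecreasing in $t$, and it measures the competition that $e$ faces. For a single item it is the largest class seen so far. When $e$ arrives, the seller can compute all of her past levels with independence queries.

The main rule compares these levels with a grid that becomes twice as fine in each epoch. A customer's threshold is the first grid point above her level. She is accepted if her class reaches the threshold and her level has never done so. Two simpler rules handle customers whose level catches up with their class.

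> **Algorithm 3 (Matroid procedure).** Run one of the following three rules, chosen uniformly at random.
>
> **Evolving threshold rule.**
> 1. Let $N=14h$ and $t_k=k/(2N)$. For $1\le k\le N$, epoch $k$ is $[t_{k-1},t_k)$.
> 2. Draw $\sigma$ uniformly from $\{1,\dots,15h\}$, and then $z$ uniformly from $\{0,\dots,2^\sigma-1\}$.
> 3. For $k\le\min\{\sigma,N\}$, let $\Delta_k=2^{\sigma-k}$ and $\Gamma_k=z+\Delta_k\mathbb Z$. Let $\tau_k(e)$ be the smallest point of $\Gamma_k$ strictly above $\ell_e(t_{k-1})$.
> 4. Accept a customer $e$ arriving at time $t$ in an epoch $k\le\min\{\sigma,N\}$ if
> $$\ell_e(t_i)<\tau_i(e)\ \text{ for all }1\le i<k,\qquad\text{and}\qquad\ell_e(t)<\tau_k(e)\le c(e).\tag{2}$$
> Reject everyone else.
>
> **Frozen threshold rule.**
> 1. Reject everyone before time $1/2$, and write $F_x=F_x(1/2)$.
> 2. Draw a uniform residue modulo $h$. Let $\Lambda$ be the set of $x\in\{1,\dots,L\}$ with that residue, and set $A_x=\emptyset$ for $x\in\Lambda$.
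> 3. When $e$ arrives, let $x$ be the largest member of $\Lambda$ with $x\le\ell_e(1/2)$. Accept $e$ and add her to $A_x$ if $x$ exists, $c(e)\ge x$, and $e\notin\operatorname{span}(F_{x+h}\cup A_x)$.
>
> **Fixed threshold rule.** Draw $x$ uniformly from $\{1,\dots,L\}$. Accept each customer of class at least $x$ who keeps the accepted set independent.

In each rule, a class threshold $x$ amounts to a posted price of $2^{x-1}$.

The evolving threshold rule never checks a customer against the accepted set. The next lemma shows that no check is needed. This is what lets us analyze each customer separately.

**Lemma 3.** *On every arrival sequence, each of the three rules accepts an independent set.*

*Proof.* The claim is immediate for the fixed threshold rule.

Suppose the frozen threshold rule accepts a circuit. Let $x$ be the smallest index such that the circuit meets $A_x$, and let $e$ be the last element of the circuit added to $A_x$. Every other element of the circuit either entered $A_x$ earlier or lies in $\operatorname{span}F_{x+h}$. Then $e$ would have been rejected.

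Now consider the evolving threshold rule. The thresholds of an accepted customer $f$ do not increase up to her arrival. Indeed, if epoch $i$ precedes her arrival epoch, then $\tau_i(f)\in\Gamma_i\subseteq\Gamma_{i+1}$, and $\tau_i(f)>\ell_f(t_i)$ by (2). Hence $\tau_{i+1}(f)\le\tau_i(f)$.

Write $\tau(f)$ for the threshold of $f$ in her arrival epoch, and suppose that a circuit $C$ is accepted. Among the members of $C$ with the smallest threshold, let $e$ be the last to arrive. Say she arrives at time $t$ in epoch $k$, and put $x=\tau(e)$. Then $x\in\Gamma_k$ and $x\ge1$. We claim that every $f\in C\setminus\{e\}$ lies in $\operatorname{span}F_x(t)$.

- If $f$ arrives before $e$, then $c(f)\ge\tau(f)\ge x$, so $f\in F_x(t)$.
- If $f$ arrives after $e$, then $\tau_k(f)\ge\tau(f)>x$. Since $\tau_k(f)$ is the first point of $\Gamma_k$ above $\ell_f(t_{k-1})$, and $x\in\Gamma_k$, we have $\ell_f(t_{k-1})\ge x$. So $f\in\operatorname{span}F_x(t_{k-1})\subseteq\operatorname{span}F_x(t)$.

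Therefore $e\in\operatorname{span}(C\setminus\{e\})\subseteq\operatorname{span}F_x(t)$. This says $\ell_e(t)\ge x$, which contradicts (2). ∎

### 4.2. Competitive Analysis

**Theorem 1.** *On every calibrated instance, Algorithm 3 earns at least $(OPT(\mathcal S)-r)/(360h)$ in expectation. Consequently, there is an $O(\log\log r)$-competitive algorithm for the Byzantine secretary problem on every matroid of rank at most $r$.*

**Remark 1.** The algorithm uses polynomially many independence queries. It needs neither the number of customers nor the size of either group. We have not optimized the constants.

*Proof of Theorem 1.* Take an optimal solution for $\mathcal S$ and delete its members of value below $1$. The remaining independent set $O$ has $w(O)\ge OPT(\mathcal S)-r$. Each $e\in O$ satisfies $2^{c(e)-1}\le w(e)<2^{c(e)}$.

For $e\in O$, let $\ell^0_e(t)$ be her level in the arrival sequence from which she has been removed. This function is independent of her arrival time, and it agrees with $\ell_e(t)$ up to that time. Define
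$$\pi_e=\mathbb P\bigl(\ell^0_e(1/2)\ge c(e)\bigr).$$
We distinguish whether or not the competition catches up with $e$ by time $1/2$.

**Case (i): $\ell^0_e(1/2)<c(e)$.**

**Lemma 4.** *Fix the arrival times of all customers other than $e$, and suppose that $\ell_e^0(1/2)<c(e)$. Then the evolving threshold rule accepts $e$ with probability at least $1/(120h)$.*

*Proof.* Put $\mu_k=\ell_e^0(t_k)$ and $\gamma_k=c(e)-\mu_k$. These gaps satisfy
$$L\ge\gamma_0\ge\gamma_1\ge\dots\ge\gamma_N\ge1.$$
Set $\gamma_k=\gamma_0$ for $k<0$. Let $\lambda=10/9$, and call epoch $k$ *calm* if $\gamma_{k-d}\le\lambda^d\gamma_k$ for all $d\ge1$.

We first count the calm epochs. Let $\psi_k=k+\log_\lambda\gamma_k$ for $0\le k\le N$. Epoch $k$ is calm exactly when $\psi_k\ge\max_{0\le i<k}\psi_i$. Also $\psi_k\le\psi_{k-1}+1$. So the running maximum of $\psi$ grows only in calm epochs, and by at most one in each. Since $\lambda^7>2$,
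$$\psi_N-\psi_0\ge N-\log_\lambda L\ge7h.$$
Thus at least $7h$ epochs are calm.

Suppose that $e$ arrives in a calm epoch $k$ and that $\sigma=k+\lfloor\log\gamma_k\rfloor$. This value of $\sigma$ lies in $\{k,\dots,15h\}$, and it gives $\gamma_k/2<\Delta_k\le\gamma_k$.

Call the shift $z$ *bad* if $\Gamma_i$ meets $(\mu_{i-1},\mu_i]$ for some $1\le i\le k$. Each integer belongs to $\Gamma_i$ with probability $1/\Delta_i$, and $\Delta_i=2^{k-i}\Delta_k$. By a union bound and summation by parts,
$$
\begin{aligned}
\mathbb P(z\text{ is bad})
&\le\frac1{\Delta_k}\sum_{i=1}^k2^{-(k-i)}(\gamma_{i-1}-\gamma_i)
=\frac1{\Delta_k}\sum_{d\ge1}2^{-d}(\gamma_{k-d}-\gamma_k)\\
&\le\frac{\gamma_k}{\Delta_k}\sum_{d\ge1}2^{-d}(\lambda^d-1)
=\frac{\gamma_k}{4\Delta_k}<\frac12.
\end{aligned}
$$

If $z$ is not bad, then $\mu_i<\tau_i(e)$ for all $i\le k$. At her arrival time $t$ we also have
$$\ell_e(t)\le\mu_k<\tau_k(e)\le\mu_{k-1}+\Delta_k\le\mu_k+\gamma_k=c(e).$$
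So (2) holds and she is accepted.

Each epoch has length $1/(28h)$. Her acceptance probability is therefore at least
$$7h\cdot\frac1{28h}\cdot\frac1{15h}\cdot\frac12=\frac1{120h}.\qquad∎$$

Let $W_{\rm ev}$, $W_{\rm fr}$ and $W_{\rm fx}$ be the expected values earned by the evolving, frozen and fixed threshold rules. Lemma 4 gives
$$120h\,W_{\rm ev}\ge\sum_{e\in O}(1-\pi_e)\,w(e).\tag{3}$$

**Case (ii): $\ell^0_e(1/2)\ge c(e)$.**

Here the frozen threshold rule loses value only because of customers at least $h$ classes higher. Those customers are valuable enough for the fixed threshold rule to recover the loss.

**Lemma 5.** $\displaystyle hW_{\rm fr}+W_{\rm fx}\ge\frac14\sum_{e\in O}\pi_e\,w(e)$.

*Proof.* For $1\le x\le L$, let $X_x$ be the set of $e\in O$ who have class $x$, arrive in $[1/2,1]$, and satisfy $\ell_e(1/2)\ge x$. By independence, $e\in X_{c(e)}$ with probability $\pi_e/2$. Therefore
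$$\mathbb E\sum_{x=1}^L2^{x-1}|X_x|\ge\frac14\sum_{e\in O}\pi_e\,w(e).\tag{4}$$

Fix $x\in\Lambda$ and $e\in X_x$. If $\ell_e(1/2)\ge x+h$, then $e\in\operatorname{span}F_{x+h}$. Otherwise the frozen threshold rule assigns her the index $x$, and it either accepts her or finds her spanned. So at the end, $X_x\subseteq\operatorname{span}(F_{x+h}\cup A_x)$. As $X_x$ is independent,
$$|A_x|\ge|X_x|-\operatorname{rank}F_{x+h}.$$
Every member of $A_x$ has value at least $2^{x-1}$, and each $x$ belongs to $\Lambda$ with probability $1/h$. Using $2^h=L$ and $F_x=\emptyset$ for $x>L$, we obtain
$$hW_{\rm fr}\ge\mathbb E\sum_{x=1}^L2^{x-1}|X_x|-\frac1L\,\mathbb E\sum_{x=1}^L2^{x-1}\operatorname{rank}F_x.$$

With threshold $x$, the fixed threshold rule accepts at least $\operatorname{rank}F_x$ customers, each of value at least $2^{x-1}$. The subtracted term is thus at most $W_{\rm fx}$. Combining this with (4) proves the lemma. ∎

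Adding (3) to four times the inequality of Lemma 5 gives
$$120h\,(W_{\rm ev}+W_{\rm fr}+W_{\rm fx})\ge w(O)\ge OPT(\mathcal S)-r.$$
This is the first claim of Theorem 1. The second follows from Lemmas 2 and 3 with $\alpha=360h$. ∎

## 5. A Mechanism for Combinatorial Auctions

### 5.1. The Algorithm

The seller keeps $K=O(h)$ ledgers, each of which records a feasible allocation. The $k$th sale of an item is entered in ledger $k$. One ledger, chosen at random, is carried out, and the others serve only to move prices.

The price of an item depends on how far its sales have run ahead of a quota that grows linearly in time. This resembles the evolving threshold of Hwang et al. (2018), but when sales run ahead of the quota, we raise the price doubly exponentially in the excess instead of refusing to sell.

> **Algorithm 4 (Auction procedure).**
> 1. Let $N=4h+4$ and $K=N+h$. Split $[0,1]$ into $N$ epochs of equal length. Draw $k^*$ uniformly from $\{1,\dots,K\}$.
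> 2. Each item $j$ has a level $a_j=0$, an excess $s_j=0$, and a ledger number $k_j=1$. Its price is always
> $$p_j=2^{\,a_j+2^{s_j}}.$$
> 3. **Tick.** At each of the $N-1$ boundaries between epochs, set $s_j\leftarrow\max\{s_j-1,0\}$ for every item.
> 4. **Arrival.** When customer $e$ arrives:
>    - For each $k\le K$, find her demanded bundle $D_k$ among the items $M_k=\{j:k_j=k\}$ at the current prices.
>    - Give her $D_{k^*}$ and charge her its price.
>    - For every $j\in D_1\cup\dots\cup D_K$, record a *sale*: set $a_j\leftarrow a_j+2^{s_j}$, and then increase $s_j$ and $k_j$ by one.

An item enters each ledger at most once, so the allocation is always feasible. The choice of $k^*$ has no effect on prices or ledgers. Each customer answers $K$ demand queries, and her answers do not affect her own offer.

### 5.2. Competitive Analysis

**Theorem 2.** *On every calibrated instance, the expected welfare of Algorithm 4 is at least*
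$$\frac{OPT(\mathcal S)-4m}{8K}\ \text{ for XOS valuations},\qquad\frac{OPT(\mathcal S)-2m}{NK}\ \text{ for subadditive valuations}.$$
*Consequently, in the Byzantine model there is a universally truthful online mechanism that is $O(\log\log m)$-competitive for XOS valuations and $O((\log\log m)^2)$-competitive for subadditive valuations.*

**Remark 2.** The mechanism does not need to know which class the valuations belong to. The additive functions that define an XOS valuation appear only in the analysis.

*Proof of Theorem 2.* We begin with two facts that hold on every arrival sequence of a calibrated instance. The first says that the ledgers never run out.

**Lemma 6.** *A sale of item $j$ can occur only when $s_j\le h-1$. At all times, $s_j\le h$ and $k_j\le K$.*

*Proof.* If $j$ belongs to a demanded bundle $D$, then optimality of $D$ and subadditivity give
$$p_j\le v_e(D)-v_e(D\setminus\{j\})\le v_e(\{j\})<2^L.$$
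Hence $2^{s_j}<L$, which means $s_j\le h-1$. It follows that $s_j\le h$ always.

Each sale raises $s_j$ by one, and each of the $N-1$ ticks lowers it by at most one. So there are at most $h+N-1$ sales, and $k_j\le K$. ∎

The second fact says that a price rarely overshoots. Fix an item and an integer target $g\ge1$, and drop the subscript $j$. We say that the item *overshoots $g$* when
$$a<g<a+2^s.$$
In words, its price exceeds $2^g$ although it has never sold for as much as $2^g$.

**Lemma 7.** *At most $2h+1$ epochs contain a moment at which the item overshoots $g$.*

*Proof.* Once $a\ge g$, the item never overshoots again. While $a<g$, define
$$y=\min\{h,\lfloor\log(g-a)\rfloor\},\qquad\Phi=y+\max\{s,y\}.$$
Since $s\le h$, the item overshoots exactly when $s>y$. The potential $\Phi$ is nonnegative and starts at no more than $2h$. A tick never raises it, and a tick during an overshoot lowers it by one.

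Consider a sale after which we still have $a<g$. Before this sale, $2^s<g-a$ and $s\le h-1$, so $s\le y$ and $\Phi=2y$. Let $y'\le y$ be the new value of $y$. The new potential is $\max\{y'+s+1,\,2y'\}$.

- If $s<y$, this is at most $2y$.
- If $s=y$, then $y<h$, so $g-a<2^{y+1}$. The sale leaves a gap smaller than $2^y$. Hence $y'\le y-1$, and the new potential is again at most $2y$.

So such a sale never raises $\Phi$.

Finally, take any epoch that contains an overshoot, other than the last such epoch. No sale can occur during that overshoot, because it would make $a>g$. The overshoot therefore lasts until the tick that closes the epoch, and this tick lowers $\Phi$ by one. There can be at most $2h$ such epochs. ∎

Let $u_e$ be the utility of customer $e$ summed over all ledgers, and let $\mathrm{rev}_j$ be the sum of the prices at which item $j$ is sold. Both are nonnegative. Since $k^*$ is uniform and independent of the ledgers,
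$$K\,\mathbb E[ALG]=\sum_e\mathbb E[u_e]+\sum_j\mathbb E[\mathrm{rev}_j].\tag{5}$$
By Lemma 6, the sets $M_1,\dots,M_K$ partition $M$. At the prices faced by $e$, subadditivity gives, for every $T\subseteq M$,
$$u_e\ge\sum_{k=1}^K\bigl(v_e(T\cap M_k)-p(T\cap M_k)\bigr)\ge v_e(T)-p(T).\tag{6}$$

Fix an optimal allocation $(O_e)_{e\in\mathcal S}$. When analyzing $e\in\mathcal S$, we condition on all other arrival times and consider the run without $e$. That run is then fixed. Her arrival time is uniform, and the state she finds is the state of that run at her arrival time.

**Case (i): XOS valuations.**

There are numbers $q_j\ge0$ with $q(O_e)=v_e(O_e)$ and $q(T)\le v_e(T)$ for all $T\subseteq O_e$. For $j\in O_e$, let $Z_j$ indicate that $p_j\le q_j/2$ when $e$ arrives. Applying (6) to the set of these items gives
$$u_e\ge\sum_{j\in O_e}Z_j\,q_j/2.$$

For $j\in O_e$ with $q_j\ge4$, take the target $g_j=\lfloor\log q_j\rfloor-1\ge1$, so that $q_j/4<2^{g_j}\le q_j/2$. By Lemma 7, with probability at least $1-(2h+1)/N\ge1/2$, item $j$ does not overshoot $g_j$ when $e$ arrives.

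On that event, either $a_j+2^{s_j}\le g_j$ and hence $Z_j=1$, or $a_j\ge g_j$ and the item has already sold for $2^{a_j}>q_j/4$. Thus
$$\mathbb E\bigl[Z_jq_j/2+\mathrm{rev}_j\bigr]\ge q_j/8.$$
The items with $q_j<4$ contribute at most $4m$ to the optimum. Summing over the others and using (5), we get $K\,\mathbb E[ALG]\ge(OPT(\mathcal S)-4m)/8$.

**Case (ii): Subadditive valuations.**

Here we take the targets from the run itself. For $j\in O_e$, let $b_j$ be the level of item $j$ at the end of epoch $N/2$ in the run without $e$, and put $g_j=b_j+1$.

In that run, $a_j<g_j$ throughout the first $N/2=2h+2$ epochs. By Lemma 7, at least one of these epochs contains no overshoot of $g_j$. Throughout that epoch, $p_j\le2\cdot2^{b_j}$.

Assign each $j\in O_e$ to such an epoch. This partitions $O_e$ into sets $T_1,\dots,T_{N/2}$. If $e$ arrives in epoch $i\le N/2$, apply (6) with $T=T_i$. By subadditivity, her conditional expected utility satisfies
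$$N\,\mathbb E[u_e]\ge\sum_{i=1}^{N/2}\Bigl(v_e(T_i)-2\sum_{j\in T_i}2^{b_j}\Bigr)\ge v_e(O_e)-2\sum_{j\in O_e}2^{b_j}.$$

With probability $1/2$, she arrives after epoch $N/2$. In that event item $j$ reaches level $b_j$ in the actual run as well, so $\mathrm{rev}_j\ge2^{b_j}-1$. Hence $4\,\mathbb E[\mathrm{rev}_j]\ge2\cdot2^{b_j}-2$, and
$$N\,\mathbb E[u_e]+4\sum_{j\in O_e}\mathbb E[\mathrm{rev}_j]\ge v_e(O_e)-2|O_e|.$$
The right-hand side does not depend on the conditioning, so the inequality also holds unconditionally. Sum it over $e\in\mathcal S$. Since the sets $O_e$ are disjoint and $N\ge4$, identity (5) gives $NK\,\mathbb E[ALG]\ge OPT(\mathcal S)-2m$.

In both cases (1) holds, with $\alpha=8K=O(h)$ and $\alpha=NK=O(h^2)$ respectively. Lemma 2 completes the proof. ∎

## 6. Discussion of the Results

### 6.1. Offline Auctions

In the classical offline problem, all bidders are present at once and the benchmark is the full optimum $OPT$. The seller can then generate the arrival times herself.

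**Corollary 1.** *There is a polynomial-time, universally truthful mechanism for combinatorial auctions whose expected welfare is $\Omega(OPT/\log\log m)$ for XOS valuations and $\Omega(OPT/(\log\log m)^2)$ for subadditive valuations. It asks each bidder at most one value query and $O(\log\log m)$ demand queries.*

*Proof.* With probability $1/2$, sell $M$ as one bundle in a second-price auction. Otherwise, give the bidders independent uniform arrival times and run Algorithm 2 with Algorithm 4 as its procedure. Only the order of the bidders and the time intervals containing them need to be drawn. Both branches are truthful for every outcome of the coins, and the query bounds follow from their descriptions.

The first branch earns $w(e_1)\ge\theta$, and $OPT\le w(e_1)+V^*$. If $V^*\le2\theta$, this branch alone earns at least $OPT/3$. If $V^*>2\theta$, condition (b) holds because there are no adversarial customers, and the second branch earns at least $V^*/(128\alpha)$ by Lemma 2. In either case, the expected welfare is at least $OPT/(256\alpha)$, with $\alpha$ as in the proof of Theorem 2. ∎

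### 6.2. Comparison with Existing Algorithms

Table 1 lists the best earlier ratios known to us.

| Problem | Earlier ratio | This paper |
|---|---|---|
| Byzantine secretary, general matroids | $O((\log^*n)^2\log r)$ (Argue et al. 2022) | $O(\log\log r)$ |
| Byzantine secretary, partition matroids | $O((\log\log n)^2)$ (Bradac et al. 2020) | $O(\log\log r)$ |
| Universally truthful auctions, submodular or XOS | $O((\log\log m)^2)$ (Assadi et al. 2021) | $O(\log\log m)$ |
| Universally truthful auctions, subadditive | $O((\log\log m)^3)$ (Assadi et al. 2021) | $O((\log\log m)^2)$ |

*Table 1: Competitive and approximation ratios. The auction rows allow polynomially many value and demand queries.*

The evolving threshold accounts for the single power of $h$ in the first three rows. A seller who searches for prices over $h$ epochs, and sells in one random epoch, pays a factor of $h$ twice. She must choose the right epoch, and the valuable customer must arrive in it. In Algorithms 3 and 4, a constant fraction of all arrival times are suitable, so only the guess of $\sigma$ or $k^*$ is paid for.

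## 7. Conclusion

We have shown that every matroid admits a doubly logarithmic competitive ratio in the Byzantine secretary model, however many adversarial customers there are. The same principle improves the approximation ratios of universally truthful auctions for XOS and subadditive valuations. Neither result requires the past to be a representative sample of the future. It is enough that each benchmark customer arrives at a time independent of everything else.

Several questions are not answered here. One is whether the second factor of $\log\log m$ for subadditive valuations can be removed. It arises only when we split an optimal bundle among epochs. Another is whether intersections of matroids admit a ratio with a single doubly logarithmic factor. The most important is whether an offline truthful mechanism can reach a constant ratio with polynomially many queries.

## Appendix: Proof of Lemma 1

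Let $\rho=V^*/\theta\in[1,R]$. For $j\ge2$, put $x_j=8^j\rho^2\theta$. Let $B_j$ be the largest stand-alone value of an adversarial customer arriving in $[2^{-j},1]$, or $0$ if there is none. These numbers are deterministic.

Because there are finitely many customers, there is a smallest $j\ge2$ with $B_j\le x_j$. Fix this $j$. If $j=2$ and $\rho>2$, then (b) holds. In the remaining cases we prove (a). Define the target
$$y=\begin{cases}x_{j-1}&\text{if }j\ge3,\\ \theta&\text{if }j=2\text{ and }\rho\le2.\end{cases}$$

Consider the event that Algorithm 1 draws this $j$, that $e_2$ arrives in $[2^{-j},2^{1-j})$, and that $e_1$ arrives in $[1/2,1]$. Its probability is $2^{1-j}\cdot2^{-j}\cdot\frac12=4^{-j}$. On this event, both $U$ and $y$ lie in $[\theta,x_j]$.

Moreover, some customer of stand-alone value at least $y$ arrives after the observation window. If $j\ge3$, this follows from $B_{j-1}>x_{j-1}$. If $j=2$, the customer is $e_1$.

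There is an integer $k$ with $y/2<2^kU\le y$, and it satisfies
$$1+|k|\le2+\log(x_j/\theta)=2+3j+2\log\rho\le4j\sqrt\rho.$$
The last step uses $j\ge2$ and $2\log\rho\le8(\sqrt\rho-1)$. Since $\sum_{k\in\mathbb Z}(1+|k|)^{-2}<3$, this $k$ is drawn with probability at least $1/(48j^2\rho)$. The algorithm then serves a customer of value more than $y/2$. Its expected value is therefore at least
$$\frac{y}{96\cdot4^jj^2\rho}.$$

If $j\ge3$, this equals $2^jV^*/(768j^2)\ge V^*/864$. If $j=2$ and $\rho\le2$, it is at least $\theta/12288\ge V^*/24576$. Both bounds exceed $2^{-15}V^*$. ∎
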